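# Disorder and interaction in a Majorana chain: proof of infinite-randomness scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of Majorana fermions with random hopping and a local four-Majorana interaction. Whether its infinite-randomness critical point survives the interaction has been disputed on the basis of numerics and approximate renormalization-group arguments. We settle this question rigorously for a Kitaev chain with attractive nearest-neighbor interaction and strong but finite disorder. At a critical value of the staggering, the logarithms of the gap and of the end-to-end correlation function both scale as $\sqrt L$. Up to one scale factor, their joint distribution converges to that of the non-interacting chain. The proof uses a cluster representation, in which a suitable difference of order and disorder correlations is nearly independent of the time scale. This allows us to construct the renormalized random walk that governs the interacting chain.

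## I. INTRODUCTION

A critical chain of free Majorana fermions with random hopping flows to an infinite-randomness fixed point [1]. Its gap obeys $\ln(1/\Delta)\sim\sqrt L$, and the distributions of the gap and of the end-to-end correlation were found by Fisher and Young [2]. Fisher expected interactions to be irrelevant at this fixed point.

Karcher, Sonner, and Mirlin [3] reached the opposite conclusion. They argued that, unlike for complex fermions, the interaction generates a relevant operator made of four Majoranas of one sublattice. Their density-matrix renormalization group (DMRG) data indicated clean Ising behavior for attraction and localization for repulsion; see also Ref. [4]. Later DMRG work by Chepiga and Laflorencie [5] found infinite-randomness scaling for both signs.

The analytical evidence is incomplete. Truncated strong-disorder renormalization schemes favor irrelevance [6], but the full flow generates higher-order couplings that have not been controlled [7,8]. Anomaly arguments constrain the ground state [9,10] without determining the universality class. Infinite-disorder behavior has been established mathematically for the classical random-field Ising chain [11]. We know of no such proof for a non-integrable quantum chain.

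In this work we prove the Fisher–Young scaling law for an interacting Majorana chain of class BDI. The symmetry argument of Ref. [3] applies to this chain, so the instability proposed there is not a general property of interacting Majoranas. The proof requires strong disorder and an attractive interaction on every second four-site plaquette. It does not cover repulsion, or the self-dual interaction simulated in Refs. [3,5].

The paper is organized as follows. Section II defines the model, states the result, and introduces the cluster representation. In Sec. III we determine how correlations in a fixed sample depend on the time scale. In Sec. IV we combine this with the statistics of disorder in an induction over scales. Section V contains a summary. Three technical steps are proved in the Appendices.

## II. MODEL

### A. Majorana chain

For even $L$ we consider

$$H=-\sum_{j=1}^{L-1} i t_j\gamma_j\gamma_{j+1}+\sum_{j\ \rm even} g_j\,\gamma_j\gamma_{j+1}\gamma_{j+2}\gamma_{j+3},\qquad g_j=g\,t_jt_{j+2},\tag{1}$$

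with $t_0=t_L=0$ and

$$t_j=\exp\{-W[1+(-1)^j\delta]\,\xi_j\}.\tag{2}$$

The $\xi_j$ are independent and uniform on $[0,1]$. Here $W$ is the disorder strength and $|\delta|\le\frac12$ is the staggering. In terms of the complex fermions built from $\gamma_{2m}$ and $\gamma_{2m+1}$, a coupling $g>0$ is a nearest-neighbor density-density attraction.

The Jordan–Wigner transformation, with one spin for each odd $j$, gives

$$H=-\sum_{j\ \rm odd}t_j\sigma^x_j-\sum_{j\ \rm even}\left(t_j\sigma^z_{j-1}\sigma^z_{j+1}+g_j\sigma^z_{j-1}\sigma^z_{j+3}\right).\tag{3}$$

For $g=0$, the low-energy physics is governed by the random walk [1,2]

$$S(y)-S(x)=\sum_{x\le j<y}(-1)^j\ln(1/t_j).\tag{4}$$

### B. Main result

Let $\Delta_L$ be the difference between the lowest energies in the two parity sectors. Let $K_L=|\langle i\gamma_1\gamma_L\rangle|=\langle\sigma_1^z\sigma^z_{L-1}\rangle$ in the ground state.

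**Theorem.** *There is $W_0$ with the following property. For all $W\ge W_0$ and $0\le g\le\frac14$ there exist $\delta_c$ and $s>0$ such that, at $\delta=\delta_c$,*

$$\frac{\big(\ln\Delta_L^{-1},\ \ln K_L^{-1}\big)}{s\sqrt L}\ \longrightarrow\ \big(M,\ M+\mathcal B(1)\big),\qquad M=\max_{0\le u\le v\le1}[\mathcal B(u)-\mathcal B(v)],\tag{5}$$

*in distribution as $L\to\infty$. Here $\mathcal B$ is a standard Brownian motion.*

Thus $\psi=\frac12$ and $z=\infty$, and the limit law does not depend on $g$. Below, $C$ denotes constants independent of $W$, $g$, $\delta$, and the scale.

### C. Cluster representation

Call the vertical strip between the world lines of Majoranas $j$ and $j+1$ *column* $j$. Odd columns are white and even columns are black. A *rung* in column $j$ at imaginary time $\tau$ cuts that column and joins columns $j\pm1$.

Place rungs at Poisson rate $t_j$ for odd $j$ and $2(t_j-g_{j-2}-g_j)\ge t_j$ for even $j$. In addition, place simultaneous *double rungs* in the even columns $j,j+2$ at rate $4g_j$. Give each white cluster a weight 2. The identity $1+\sigma_1\sigma_2+\sigma_2\sigma_3+\sigma_1\sigma_3=4\delta_{\sigma_1\sigma_2}\delta_{\sigma_2\sigma_3}$ shows that this is a Fortuin–Kasteleyn representation [12,13] of Eq. (3). It is planar: white and black paths cannot cross, and they are separated by *interfaces*.

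A *chain* is an interval of columns whose two end columns, the *walls*, have the same color and carry no rungs. A double rung extending beyond a wall is erased at a black wall. At a white wall its inner half is kept. This changes the outermost bond in Eq. (3) by at most 25%. The physical chain has black walls.

A configuration becomes whiter when rungs are added in black columns or removed from white ones. The number of white clusters is supermodular, also with double rungs, so the following standard facts hold [12,13].

- **(F1)** Events monotone in the same direction are positively correlated (FKG). Conditioning on the outside of a region only imposes a boundary condition, and the law is monotone in it. Free ends in time and black walls are the blackest conditions. Wired ends and white walls are the whitest.
- **(F2)** Conditional rung intensities are within a factor 4 of the bare rates.
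- **(F3)** Two-point $\sigma^z$ correlations equal white connection probabilities.

Let $\phi$ be the measure of a chain in infinite time. It is invariant under time translation and reflection. For a Majorana position $x$ and a color $c\in\{w,b\}$, let $x^c$ be the adjacent column of that color. We define

$$\begin{aligned}G^c_T(x,y)&=\phi\big[(x^c,0)\leftrightarrow(y^c,0)\text{ by a }c\text{-path in }|\tau|\le T\big],\\ d^c_\Gamma&=-\ln G^c_{e^\Gamma},\qquad D_\Gamma=d^w_\Gamma-d^b_\Gamma .\end{aligned}\tag{6}$$

The logarithmic scales $\Gamma$ are non-negative integers. The *cost* $d^c_\Gamma$ is non-increasing in $\Gamma$ and obeys the triangle inequality, by FKG. For an interval $J=[x,y]$ we write $D_\Gamma(J)=D_\Gamma(x,y)$ and $S(J)=S(y)-S(x)$.

A path needs a rung in each column of the opposite color that it passes, and one rung per column suffices. Since $g_j\le t_jt_{j+2}$, fact (F2) gives

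$$d^c_\Gamma(J)\le CW|J|,\qquad |D_\Gamma(J)-S(J)|\le C(1+\Gamma)|J|.\tag{7}$$

## III. FLOW WITH THE TIME SCALE IN A FIXED SAMPLE

### A. Mixing in imaginary time

Let $\mathcal N(t)$ be the mean number of differing rungs in a monotone coupling of the wired and free measures of duration $t$. An argument of the Imry–Ma type [14] (Appendix A) bounds its disorder average for a chain $I$, uniformly in $t$:

$$\mathbb E\,\mathcal N(t)\le C|I|^2.\tag{8}$$

Let $n(T)$ be the number of interfaces that cross the window $[0,T]$ from bottom to top. For large $N$, we call a chain *regular* with parameters $(N,\Gamma_{\min},\Gamma_{\max})$ if:

- $|I|$, $W$, and $\Gamma_{\max}$ are at most $e^N$;
- $\phi[n(e^{\Gamma_{\min}})\le N]\ge\frac34$;
- $\mathcal N(t)\le e^N$ for $1\le t\le e^{2\Gamma_{\max}}$.

In the rest of this Section the chain is regular, and

$$T_*=e^{\Gamma_{\min}+7N},\qquad R=e^{4N^2},\qquad \eta=N^6 .$$

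Let $E$ be an event in a time window. Let $\phi'$ be the measure with arbitrary boundary conditions at time distance at least $T_*$ from that window. We show in Appendix A that

$$e^{-2N}\phi(E)\le\phi'(E)\le e^{2N}\phi(E),\qquad \phi[n(T_*)\le N]=1,\tag{9}$$

up to additive errors $\exp(-e^{3N})$. We drop such errors. They will be multiplied by at most $\exp(Ce^{2N})$ and compared with probabilities exceeding $\exp(-Ce^{2N})$, see Eq. (7).

### B. Marks and factorization

A position $y$ is a *mark* at scale $T$ if the interface leaving $(y,0)$ upward reaches time $T$ before returning to time 0. The set of marks shrinks as $T$ grows. Marks play the role of the undecimated Majoranas in Fisher's procedure. They divide the chain into *regions* of alternating color, one for each cluster crossing $[0,T]$.

A *pattern* specifies the marks at all scales $e^\Gamma\in[T_*,e^{\Gamma_{\max}}]$. At most $e^{3N^2}$ patterns have $N$ or fewer marks. Such a pattern is *admissible* if its probability is at least $1/R$. The other patterns have total probability at most $2e^{-N^2}$.

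Call $z$ *active* at scale $T$ if it is a mark with probability at least $1/R$. Then, for both colors and $0<\tau\le2T$,

$$\phi\big[(z^c,0)\leftrightarrow(z^c,\tau)\text{ within }[0,\tau]\big]\ge R^{-3}.\tag{10}$$

Indeed, $(z^c,0)$ is joined to some fixed point at time $\tau/2$ with probability at least $e^{-N}/R$. Reflection and FKG give Eq. (10). Concatenating such connections produces a *pillar*: a vertical path that meets prescribed time slices, its *gates*, only in column $z^c$.

Correlations factorize at active positions. For $x<z<y$, with $z$ active at scale $T\ge T_*$, we prove in Appendix B that

$$G^c_T(x,y)\le R^{C}\,G^c_{3T}(x,z)\,G^c_{3T}(z,y).\tag{11}$$

### C. Flow equation

Fix an admissible pattern, a color $c$, and $x<y$. Consider the regions of the opposite color that are bounded by two marks. At a given scale, let $k_c^-$ count those contained in $[x,y]$, and let $k_c^+$ count those overlapping $(x,y)$. For $\Gamma_{\min}+\eta\le\Gamma\le\Gamma'\le\Gamma_{\max}$,

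$$\int_\Gamma^{\Gamma'}k_c^-\;-\;\eta\ \le\ d^c_\Gamma(x,y)-d^c_{\Gamma'}(x,y)\ \le\ \int_\Gamma^{\Gamma'}k_c^+\;+\;\eta .\tag{12}$$

The proof is in Appendix C. Physically, each opposing region is crossed by one tunneling event, whose time can be chosen freely in the window.

We need four consequences, all in the same range of scales.

(i) Since colors alternate, $k_w^+-k_b^-\le1$ and $k_b^+-k_w^-\le1$. Hence

$$|D_\Gamma(J)-D_{\Gamma'}(J)|\le\Gamma'-\Gamma+2\eta .\tag{13}$$

Each cost may change by as much as $N(\Gamma'-\Gamma)$, but the changes cancel in $D$.

(ii) Let $J$ be a region between two marks at scale $e^{\Gamma'}$. The cost of its own color across $J$ is at most $\ln R$. At every smaller scale, $J$ contains exactly one more region of its own color than of the other. Therefore

$$\pm D_\Gamma(J)\ge\Gamma'-\Gamma-3\eta,\tag{14}$$

with the upper sign for black $J$ and the lower sign for white $J$.

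(iii) If $J$ lies within a single region at scale $e^\Gamma$, then for both colors

$$d^c_\Gamma(J)\le3\Gamma+|D_\Gamma(J)|.\tag{15}$$

To see this, let $c$ be the color of the region and $T=e^\Gamma$. Its two ends are joined within $[0,T]$ with probability at least $1/R$. The joining path visits every $c$-column in between. By FKG and (F2), each such column has a point joined to the left end with probability at least $1/(CRT)$. Shift that point to time 0 and use Eq. (10). This gives $d_\Gamma^c(J)\le2\Gamma+\eta\le3\Gamma$. The cost of the other color differs by $|D_\Gamma(J)|$.

(iv) Let $z$ be active at scale $e^\Gamma$ and within distance $\ell$ of $x'$. Suppose all costs between positions within $\ell$ of $x'$ are at most $A$, where $A\ge\eta$. Then, for $x\le x'\le x''$ and $\Gamma+2\le\Gamma_{\max}$,

$$|D_\Gamma(x,x'')-D_\Gamma(x,x')-D_\Gamma(x',x'')|\le CA.\tag{16}$$

If $x<z<x''$, Eqs. (11) and (12) make each cost additive at $z$ up to $C\eta$, and moving $z$ to $x'$ adds $CA$. Otherwise one of the two intervals is shorter than $\ell$, and the triangle inequality suffices.

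## IV. STRONG RANDOMNESS FIXED POINT: INDUCTION OVER SCALES

### A. Renormalized random walk

Set $\beta=10^{-3}$, $\alpha=\beta/10$, $\theta=\alpha/10$, and $\epsilon=\alpha/100$. Starting from a large even $L_0$, define

$$\begin{gathered}L_{k+1}=L_k\lceil L_k^\theta\rceil,\qquad \lambda_k=L_k^{1/(2+\beta)},\\ \Gamma_k=\lceil W\lambda_k\rceil,\qquad E_k=W\lambda_k^{1+\alpha},\qquad \ell_k=\lambda_k^{2+\epsilon}.\end{gathered}\tag{17}$$

Note that $L_{k+1}/L_k\le\lambda_k^{3\theta}$. We choose $L_0$ first, then a large level $k_0$, and finally $W_0$.

Extend Eq. (2) to all integers and tile the line with nested *blocks* of length $L_k$. For a block $B$, let $B^+$ be its union with its two neighbors. Let $I_B$ be the chain on $B^+$ with black walls, and let $X(B)=D_{\Gamma_k}(B)$ computed in $I_B$.

Put $U_k=S$ for $k\le k_0$. For $k>k_0$, let $U_k-U_{k-1}$ be linear on each level-$k$ block, with increment

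$$U_k(B)-U_{k-1}(B)=\big[X(B)-U_{k-1}(B)\big]\ \text{truncated to }[-E_k,E_k].\tag{18}$$

The limit $U=\lim U_k$ exists and satisfies

$$|U(J)-U_k(J)|\le2|J|\,E_{k+1}/L_{k+1}.\tag{19}$$

The mean slope of $U$ is continuous in $\delta$. It differs from that of $S$, which is $W\delta/2$, by much less than $W$. It therefore vanishes at some $\delta_c$, and we fix $\delta=\delta_c$.

The increments (18) are bounded and have a dependence range of a few blocks. By Hoeffding's inequality, their centered sum over $J$ is sub-Gaussian with scale $CE_k\sqrt{|J|/L_k}$. The sum $\sum_kE_k/\sqrt{L_k}=W\sum_k\lambda_k^{\alpha-\beta/2}$ is much smaller than $W$. Thus $U(J)$ is sub-Gaussian with scale $CW\sqrt{|J|}$.

Each centered $U_k$ obeys the invariance principle for finitely dependent sequences. The sub-Gaussian constant of the remainder $U-U_k$ tends to zero as $k\to\infty$. Consequently

$$\frac{U(uL)-U(0)}{s\sqrt L}\longrightarrow\mathcal B(u)\tag{20}$$

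as a process on $[0,1]$, with $s$ close to $W/\sqrt{12}$. It remains to show that $U$ describes the interacting chain.

### B. Good blocks

A block $B$ of level $j$ is *good* if the following conditions hold.

- **(G1)** For each color $c$, every interval of length $\ell_j$ in $B^+$ contains a chain with $c$-walls whose wall-to-wall cost $d^c_{2\Gamma_j}$ is at least $\Gamma_j$.
- **(G2)** In $I_B$, with probability at least $1-1/\lambda_j$, the block $B$ contains at most $\lambda_j^{\beta+3\epsilon}$ marks at scale $e^{\Gamma_j}$.
- **(G3)** In the chain on $B^+$ with walls of either color, $d^c_{\Gamma_j}(J)\le\Gamma_j\lambda_j^{6\epsilon}$ for both colors and $|J|\le2\ell_j$.
- **(G4)** $|X(B)-U_j(B)|\le2\Gamma_j$.
- **(G5)** $I_B$ is regular with $\eta\le\Gamma_j/10$, $\Gamma_{\min}\le\Gamma_j/2$, and $\Gamma_{\max}\ge2\Gamma_j$.

These conditions depend only on couplings within two columns of $B^+$. We now transfer them to any chain $I$ containing $B^+$ in its interior.

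Call $B$, extended by $L_j/2$ on each side, the *core*. Apply (G1) and (F1) successively to disjoint intervals. A path of either color then traverses a given stretch of length $L_j/2$ in $B^+$, within $|\tau|\le e^{2\Gamma_j}$, with probability at most

$$p_j=\exp(-\Gamma_j\lambda_j^{\beta-\epsilon}/4).$$

In a box of at most this duration with free ends, couple $I$ and $I_B$ monotonically. Reveal first the white clusters of $I$ that touch the outside of $B^+$. Off these clusters both measures have the same free boundary condition, so the configurations can be taken equal. The two laws in the core therefore differ by at most $2p_j$ in total variation.

This has three consequences.

**(T1)** By (F1), the bound (G3) holds in $I$. By (G1) and planarity, any interval of length $\ell_j$ in $B^+$ contains vertical crossings of $[0,e^{\Gamma_j}]$ of both colors, and hence a mark, with probability at least $1-2e^{-\Gamma_j}$.

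**(T2)** If $\mathcal N(e^{2\Gamma_j})\le e^{\Gamma_j/2}$ in $I$, then (G2) holds in $I$ with failure probability $2/\lambda_j$. Indeed, by (T1) we need only count interfaces confined to the core. Divide a box of duration $e^{2\Gamma_j}$ into windows of duration $e^{\Gamma_j}$. In one of them, the free and stationary laws differ by at most $Ce^{-\Gamma_j/2}$, both for $I$ and for $I_B$. The free laws were compared above.

**(T3)** If $I$ is regular with parameters as in (G5), then $D_{\Gamma_j}$ is additive at every point of $B$ up to $C\Gamma_j\lambda_j^{6\epsilon}$. This follows from (T1) and Eq. (16). Moreover, in $I$,

$$|D_{\Gamma_j}(B)-U_j(B)|\le\Gamma_j\lambda_j^{17\epsilon}.\tag{21}$$

To prove Eq. (21), cut $B$ into $\lceil\lambda_j^{10\epsilon}\rceil$ nearly equal pieces. By (G3), each has cost at most $C\Gamma_j\lambda_j^{\beta-5\epsilon}\ll\ln(1/p_j)$. Paths leaving the core are thus negligible, and so is the difference between the two free-end laws. By Eq. (9), the costs of a piece in $I$ and in $I_B$ differ by at most $\Gamma_j$. Summing with Eq. (16) in both chains, and using (G4), gives Eq. (21).

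### C. Induction

We show that a level-$k$ block is good with probability at least $1-\lambda_k^{-q}$, where $q=16/\beta$. Write $\lambda,\Gamma,\ell$ for $\lambda_k,\Gamma_k,\ell_k$. Let $j_*<j_0<j_1<k$ be the largest levels with

$$\lambda_{j_*}\le\lambda^{\beta/3},\qquad\lambda_{j_0}\le\lambda^{1-3\beta},\qquad L_{j_1}\le\lambda^2 .$$

We take $k_0$ so large that these levels exist for $k>k_0$. The difference $k-j_*$ is bounded by a constant, and $\lambda_{j_1}\ge\lambda^{1-0.6\beta}$.

#### 1. Conditions on the sample

With probability at least $1-\lambda^{-q}$, the following conditions hold in $B^+$.

- **(A1)** If $k>k_0$, at most $5(q+1)$ blocks are bad at each level $j_*\le j<k$.
- **(A2)** Every subchain has $\mathcal N(t)\le3\exp(\ln^2\Gamma)$ for $1\le t\le\exp(2\Gamma^2)$.
- **(A3)** $|U(J)|\le W\lambda^\epsilon\sqrt{|J|}$ for all $J$. Every interval of length $\ell$ contains a rise and a drop of $U$ of at least $5\Gamma$.

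For (A1), each level has at most $\lambda^3$ blocks. By induction each is bad with probability at most $\lambda^{-4}$, and blocks five apart are independent.

For (A2), apply Eq. (8) and Markov's inequality at integer $\ln t$. Any other duration is covered by three such windows.

The first part of (A3) follows from the sub-Gaussian bound. For the second part, Eq. (19) allows us to replace $U$ by $U_{j_1}$, or by $S$ if $k\le k_0$, with an error much smaller than $\Gamma$. Increments over well-separated intervals of length $10^4\lambda^2$ are then independent. Each exceeds $6\Gamma$ with probability bounded below, by the central limit theorem for $S$ and Chebyshev's inequality for the corrections. The same holds for drops. An interval of length $\ell$ offers $\lambda^\epsilon/C$ trials.

The rest of the argument is deterministic. Steps 2 and 3 concern $k>k_0$.

#### 2. Regularity of subchains

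Let $I$ be a chain in $B^+$ and $J\subset I$. Remove from $J$ the good level-$j$ blocks whose neighborhoods lie inside $I$. By (A1), at most $C$ intervals of length at most $CL_j$ remain. Repeat this on the remainder at level $j-1$, and continue down to $j_*$. The final remainder has length at most $CL_{j_*}\le\lambda^\beta$.

Apply this decomposition to $J=I$, starting at $j=j_0-1$. Marks only disappear as the scale grows, so (T2) can be used at each level. With probability at least $\frac34$,

$$n(e^{\Gamma_{j_0-1}})\le3L_k\lambda_{j_0-1}^{-2+3\epsilon}+C\lambda^{\beta+3\epsilon+3\theta}\le\lambda^{8\beta}.$$

Hence $I$ is regular with

$$N=\lceil\lambda^{8\beta}+2\ln^2\Gamma\rceil,\qquad\Gamma_{\min}=\Gamma_{j_0-1},\qquad\Gamma_{\max}=\Gamma^2.$$

For large $W$ we have $\eta\le\Gamma_{j_0}/10$, so (T3) applies at all levels $j_0\le j<k$.

#### 3. Comparison with the random walk

For $j_0\le j<k$ and $J\subset I$ we claim that

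$$|D_{\Gamma_j}(J)-U_j(J)|\le C(E_j+\Gamma_{j_1})+2\Gamma_j\lambda_j^{17\epsilon}\,|J|/L_j .\tag{22}$$

By (T3), the removed level-$j$ blocks produce the last term. It suffices to treat a remaining interval $J'$, with $|J'|\le CL_j$.

For $j=j_0$, continue the decomposition and add up the costs using (T1) and Eq. (7). Both costs of $J'$ are at most $C\Gamma_{j_0}\lambda^{\beta+3\theta+5\epsilon}\le\Gamma_{j_1}$. By (A3) and Eq. (19), also $|U_{j_0}(J')|\le\Gamma_{j_1}$.

For $j>j_0$, replace $D_{\Gamma_j}$ by $D_{\Gamma_{j-1}}$ using Eq. (13), and $U_j$ by $U_{j-1}$ using Eq. (18). The error is at most $CE_j$. Equation (22) at level $j-1$ completes the step, because $17\epsilon+3\theta<\alpha$. The number of steps is bounded, so $C$ remains bounded.

Now take $j=j_1$ and use Eq. (19). With $\Gamma_-=\Gamma_{j_1}\le\Gamma/10$ we obtain

$$|D_{\Gamma_-}(J)-U(J)|\le\Gamma/10\qquad\text{for }|J|\le2\ell .\tag{23}$$

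#### 4. Initial levels

For $k\le k_0$, take $W$ so large that $N=\lceil2\ln^2\Gamma\rceil$ exceeds the length of $B^+$. By (A2), every subchain is regular with $\Gamma_{\min}=0$ and $\Gamma_{\max}=\Gamma^2$.

Set $\Gamma_-=\eta$. By Eq. (7), $|D_{\Gamma_-}(J)-S(J)|\le CL_{k_0}\eta$, which is $o(W)$ as $W\to\infty$. Together with Eq. (19), this gives Eq. (23). Together with Eq. (13), it gives (G4). This is the step that requires strong disorder.

#### 5. Closing the induction

Condition (G5) has been shown. For (G1), put white walls at the ends of a rise from (A3). Equations (13) and (23) give $d^w_{2\Gamma}\ge D_{2\Gamma}\ge\Gamma$. A drop with black walls is treated in the same way.

Consider consecutive marks of an admissible pattern at scale $e^\Gamma$. If they are closer than $2\ell$, Eqs. (14) and (23) give $|U(J)|\ge\Gamma/2$ between them. By (A3), their distance is therefore at least $\lambda^{2-2\epsilon}/4$. This proves (G2).

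An interval of length $2\ell$ thus meets at most $C\lambda^{3\epsilon}$ regions. By Eqs. (13), (15), (23) and condition (A3), each contributes a cost of at most $C\Gamma\lambda^{3\epsilon/2}$. This proves (G3).

Finally, for $k>k_0$, Eqs. (13) and (22) give

$$|X(B)-U_{k-1}(B)|\le2\Gamma+CE_{k-1}+2\Gamma\lambda^{17\epsilon+3\theta}\le E_k .$$

The truncation in Eq. (18) is inactive, so (G4) holds. The induction is complete.

### D. Gap and end-to-end correlation

Let $L_{k-1}<L\le L_k$. Steps 1–3 apply to the physical chain, since they do not use the values of the couplings at the walls. Put $\Gamma_-=\Gamma_{k-1}$. Both $\Gamma_-$ and $\eta$ are $o(\sqrt L)$. By Eqs. (19) and (22), with probability tending to one,

$$D_{\Gamma_-}(J)=U(J)+o(\sqrt L)\tag{24}$$

uniformly over all subchains and intervals. Let $A$ be the largest drop of $U$ in $[1,L]$. By (A3), $A\ll\Gamma_{\max}$.

*Lower bound on the gap.* By Eqs. (14) and (24), no admissible pattern has a white region at some scale $T$ with $\ln T=A+o(\sqrt L)$. A white path therefore crosses $[0,T]$ with probability at most $2e^{-N^2}\le1/(2L)$. Iterating the Simon–Lieb inequality (B1) shows that spin correlations decay in time at a rate of at least $(\ln2)/T$. By the Perron–Frobenius theorem in the $\sigma^x$ basis, $\sigma^z_j$ has a nonzero matrix element between the lowest states of the two parity sectors. Hence $\Delta_L\ge(\ln2)/T$.

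*Upper bound on the gap.* Put black walls at the ends of the largest drop. By Eqs. (13) and (24), the black cost between them is at least 1 at a scale $T$ with $\ln T=A-o(\sqrt L)$. By planarity and (F1), a white path crosses $[0,T]$ in the physical chain with probability at least $\frac12$. By (F3), this probability is at most $L^2e^{-T\Delta_L}$. Hence $\Delta_L\le\ln(2L^2)/T$. If this $\ln T$ is below $\Gamma_-$, we use instead the variational bound $\Delta_L\le2$. Altogether,

$$\ln\Delta_L^{-1}=A+o(\sqrt L).\tag{25}$$

*End-to-end correlation.* The two bounds also show that some admissible pattern loses its last marks at $\Gamma=A+o(\sqrt L)$. Apply Eq. (12) to it with $x=1$ and $y=L$. When there are $m$ white regions, $k_b^\pm=m$ and $k_w^\pm=\max(m-1,0)$. Therefore

$$D_{\Gamma_{\max}}(1,L)=D_{\Gamma_-}(1,L)+A+o(\sqrt L).$$

At $T=e^{\Gamma_{\max}}$ the black cost is at most $\ln R$. Moreover, $G^w_T(1,L)$ differs from $K_L$ by at most $2L^2e^{-T\Delta_L}$, which is negligible by Eqs. (7) and (25). Thus

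$$\ln K_L^{-1}=A+U(L)-U(1)+o(\sqrt L).\tag{26}$$

Equations (20), (25), and (26) prove the Theorem. ∎

## V. SUMMARY AND OUTLOOK

We have studied the interacting Majorana chain (1) at strong disorder. The results are as follows.

(1) The chain has a critical point with activated scaling. The gap and the end-to-end correlation follow the joint limit law (5) of the free chain. At this level, the interaction affects only $\delta_c$ and $s$.

(2) The description holds sample by sample, Eqs. (25) and (26). The bare walk $S$ is replaced by a walk $U$ whose increments are quasi-local functions of the couplings.

(3) The mechanism is the factorization (11). It makes simultaneous tunneling through several regions no more likely, up to $R^{CN}$, than independent tunneling in the same window. Independent events gain a factor of the window length for each region, so they dominate at long times.

Several questions remain open.

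(i) With interactions on all plaquettes, as in Refs. [3,5], FKG still holds for weak attraction. However, black paths no longer screen exactly, and the spin model is no longer a pair ferromagnet. Section IV B and Appendix B would need new arguments.

(ii) For repulsion the cluster weights are not positive, and our method does not apply.

(iii) An extension to weak disorder requires a different start of the induction. We have also not derived the entanglement entropy or the exponents of averaged bulk correlations.

## APPENDIX A: MIXING IN IMAGINARY TIME

*Proof of Eq. (8).* Let $F=\ln(Z_{\rm wired}/Z_{\rm free})$. Wiring removes at most $C|I|$ clusters, so $|F|\le C|I|$ for any duration.

For odd $j$, $t_j\partial F/\partial t_j$ is the difference of the mean rung numbers in column $j$. For even $j$, it is the sum, over couplings containing $t_j$, of the coupling times the time-integrated difference of the corresponding spin correlations. These terms also determine the differences of the mean numbers of single and double rungs in black columns. By (F1) all of them have definite signs. Hence $F$ is monotone in each $\xi_j$, and

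$$\mathcal N\le C\sum_j|\partial F/\partial\xi_j|.$$

Integrating the $j$th term over $\xi_j$ gives at most $C|I|$.

*Proof of Eq. (9).* Put $T_0=e^{\Gamma_{\min}}$. In a slab of duration $e^{3N}T_0$, some window of duration $T_0$ contains on average at most $2e^{-2N}$ rungs that differ between wired and free ends. By (F1), the laws of this window under any two boundary conditions can then be coupled so that, with probability at least $\frac12$, they coincide and have at most $N$ crossing interfaces.

Reveal two copies slab by slab from below until this happens, and then likewise from above. There are $e^{4N}$ slabs on each side, so the failure probability is below $\exp(-e^{3N})$.

After both successes, the boundary conditions on the remaining interval differ only in the wiring of at most $N+2$ white clusters. The conditional laws therefore differ by a factor of at most $4^{N+1}\le e^{2N}$. Since $\phi$ is a mixture over boundary conditions, the first part of Eq. (9) follows. The same sequence of trials proves the second part.

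## APPENDIX B: FACTORIZATION AT ACTIVE POSITIONS

Let $\psi$ be the measure in the box $|\tau|\le2T$ with free ends. For events in $|\tau|\le T$, it agrees with $\phi$ within a factor $e^{2N}$. Below, $x,z,y$ denote the corresponding points of color $c$ at time 0. We may assume they are distinct.

### 1. Black paths

All connections here are within $|\tau|\le T$. By Eq. (10), a black pillar at $z$ with gates at $0,\pm T,\pm2T$ exists with $\psi$-probability $a\ge R^{-12}$. Let $\pi$ be the leftmost such pillar.

No double rung can cross a black path. Given $\pi$ and everything to its left, the law on its right therefore has free boundary conditions. Let $f(\pi)$ be the conditional probability that $y$ is joined to $\pi$. By (F1), $f$ does not increase when $\pi$ moves left. Thus

$$V=\{\pi\text{ exists and }f(\pi)\le2\psi(z\leftrightarrow y)/a\}$$

is increasing in the black order. Markov's inequality gives $\psi(V)\ge a/2$.

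On $V$, a path from $x$ to $y$ meets $\pi$. It yields a connection $x\leftrightarrow z$ on or to the left of $\pi$, and a connection from $y$ to $\pi$ on the right. By FKG,

$$\frac a2\,\psi(x\leftrightarrow y)\le\psi(x\leftrightarrow y,\,V)\le\frac2a\,\psi(x\leftrightarrow z)\,\psi(z\leftrightarrow y).$$

This proves Eq. (11) for $c=b$.

### 2. White paths

A white pillar does not screen, because double rungs straddle it. We use instead that Eq. (3) is a pair ferromagnet in space-time. Write $\langle xy\rangle$ for the $\sigma^z$ correlation in the box. Besides the Griffiths inequalities we need two known results.

The Simon–Lieb inequality [15] states that, for $z$ inside and $v$ outside the box,

$$\langle zv\rangle_\phi\le\sum_{u:\ |\tau_u|=2T}\langle zu\rangle\,\langle uv\rangle_\phi .\tag{B1}$$

Next, expand $Z\langle xy\rangle$ in the $\sigma^x$ basis, where $Z$ is the partition function. Each bond insertion, or *bridge*, has a weight equal to its coupling. A flipped spin $j$ has weight $e^{-2t_j}$ per unit time. A configuration consists of closed loops and one path from $x$ to $y$. Aizenman's four-point identity [16], which follows from the switching lemma [13,17], implies

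$$\langle xyzu\rangle\le\langle xy\rangle\langle zu\rangle(1-2P)+\langle xz\rangle\langle yu\rangle+\langle xu\rangle\langle yz\rangle.\tag{B2}$$

Here $P$ is the probability that the paths $x\to y$ and $z\to u$ of two independent configurations share a point. The Griffiths inequalities give $\langle xyzu\rangle\ge\langle xy\rangle\langle zu\rangle$ and $\langle yu\rangle\le\langle yz\rangle/\langle zu\rangle$, and likewise for $x$. The total weight of meeting pairs is therefore

$$Q=Z^2\langle xy\rangle\langle zu\rangle P\le Z^2\,\frac{\langle xz\rangle\langle zy\rangle}{\langle zu\rangle}.\tag{B3}$$

By Eqs. (10) and (B1), with $v$ in the column of $z$ at time $3T$, some point $u$ on the top boundary has $\langle zu\rangle\ge R^{-7}$.

Sample independently a path from $z$ to $u$ and a path from $z$ to the mirror image of $u$. For each, record the parities of its numbers of passages through time 0 to the left of $x$ and to the right of $y$. By reflection symmetry, the two records agree with probability at least $\frac14$. In that case every curve from $x$ to $y$ intersects one of the two paths. Hence the paths $x\to y$ and $z\to u$ intersect as planar curves with probability at least $\frac18$.

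They may do so without sharing a point, if a second-neighbor bridge of one path jumps over the other. In the spirit of Ref. [18], we convert a jump into a meeting. At the time of a chosen jump, insert an empty slab of duration $e^{-N}$ into both configurations. Replace the jump by two nearest-neighbor bridges. The one on the arrival side stays at the time of the jump, and the other is placed anywhere in the slab.

Since $g_j\le t_jt_{j+2}$, the integrated new weight is at least $e^{-N}/C$ times the old one. The location of the change can be recovered as the first point of the modified path that lies on the other path. The map is thus at most two-to-one, and

$$\tfrac18Z^2\langle xy\rangle\langle zu\rangle\le Q+Ce^N(Q_++Q_-).$$

Here $Q_\pm$ refer to the boxes lengthened by $e^{-N}$ at the top or the bottom. Lengthening changes $Z$ by a bounded factor and reduces $\langle zu\rangle$ by at most a bounded factor. By (F1), the correlations $\langle xz\rangle$ and $\langle zy\rangle$ in all three boxes are bounded by $G^w_{3T}$. Equation (B3) now gives Eq. (11) for $c=w$.

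## APPENDIX C: DERIVATION OF THE FLOW EQUATION

A *plateau* is a maximal range of scales on which the marks of the pattern do not change. There are at most $N+1$ plateaus. A plateau starting at $T$ is *long* if it contains $R^{10}T$. Fix a long plateau, write $T_m=R^mT$, and omit the color index. We first prove

$$G_{T'}(x,y)\le R^{CN^2}(T'/T)^{k^+}G_{T_6}(x,y)\quad\text{for } T_6\le T'\le e^{\Gamma_{\max}},\tag{C1}$$

$$G_{T'}(x,y)\ge R^{-CN}(T'/T)^{k^-}G_{T_6}(x,y)\quad\text{for } T'\ge T_6\text{ in the plateau}.\tag{C2}$$

The *anchors* are the $c$-columns adjacent to the marks, together with the walls if they have color $c$. Consider windows of duration $T$ starting at multiples of $RT$. Call one *typical* if its marks are exactly those of the plateau.

By Eq. (9), each window is typical with conditional probability at least $R^{-2}$, given the others. Up to a negligible error, every time interval of length $2T_4$ in the range considered therefore contains a typical window. A $c$-path that crosses a typical window is joined inside it to an anchor at the bottom of the window.

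### 1. Upper bound

Cut a path from $x$ to $y$ each time it has moved by $2T_4$ in time. This produces a sequence of points, starting at $x$ and ending at $y$, whose intermediate members are anchors of typical windows. Consecutive points are joined by *links*, that is, connections of duration at most $T_5$.

Retain the first and the last link. For each of the $k^+$ regions, also retain one intermediate link spanning it, if there is one. The endpoints of the retained links can be chosen in at most $R^{CN}(T'/T)^{k^+}$ ways.

Fix one choice. Collect into groups the links that are closer than $5T_5$ in time. The first and last links belong to the same group. By Eq. (9), the probability of all retained links is at most $e^{CN^2}$ times the product of the group probabilities.

Translate the other groups into $|\tau|\le T_6/2$. Add a pillar at each anchor, with gates at $0$, $\pm T_6$, and all endpoint times of the links. Also join the two anchors of each $c$-region. By Eq. (10) and FKG, all these events occur together with probability at least $R^{-CN^2}$ times the product of the group probabilities.

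These events connect $x$ to $y$ within $|\tau|\le T_6$. This is clear if there is only one link. Otherwise, the first and last links attach $x$ and $y$ to two pillars. Consider an opposing region between these pillars. If it overlaps $(x,y)$, a retained intermediate link spans it. If it does not, the first or the last link spans it. A spanning link meets both pillars that bound the region. This proves Eq. (C1).

### 2. Lower bound

For $T'<T_{10}$, Eq. (C2) follows from monotonicity. Otherwise, apply Eq. (11) at all marks in $(x,y)$. This bounds $G_{T_6}(x,y)$ by $R^{CN}$ times the product of $G_{T_7}$ over the resulting pieces. By FKG, $G_{T'}(x,y)$ is at least the product of $G_{T'}$ over the same pieces. It therefore suffices to show, for an opposing region $[z,z']$ with $p=G_{T_7}(z,z')$, that

$$G_{T'}(z,z')\ge R^{-C}\,p\,T'/T.\tag{C3}$$

Let $E$ be the event defining $p$. Take $m=\lfloor T'/(10T_7)\rfloor$ translates of $E$, spaced by $4T_7$. Count those that occur and whose two endpoints are joined to time 0 as in Eq. (10). The mean count is at least $mpR^{-6}$. By Eq. (9), the second moment is at most $mp+2e^{2N}(mp)^2$. Hence

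$$G_{T'}(z,z')\ge R^{-13}\min(1,mp).$$

It remains to show that $mp\le R^C$. Let $n$ be the number of marks on the plateau. Couple $\omega\sim\phi$ and $\omega'\sim\phi(\,\cdot\,|E)$ monotonically, so that $\omega'$ contains all $c$-paths of $\omega$.

In $[T_7,T_8]$ the mean number of differing rungs is at most $e^N$. The configuration $\omega$ has at least $R^3$ typical windows there, and it realizes the pattern with probability at least $1/R$. Thus, with probability at least $1/(2R)$, $\omega$ realizes the pattern and agrees with $\omega'$ in a typical window.

On this event, the $c$-paths of $\omega$ rising from $z$ and $z'$ pass through distinct crossing clusters of that window. In $\omega'$ these two clusters are joined through $E$. Fewer than $n$ interfaces of $\omega'$ can then cross $[-T_7,T_8]$. The event that fewer than $n$ interfaces cross this interval therefore has $\phi$-probability at least $p/(2R)$.

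The pattern excludes every translate of this event inside $[0,T']$. By Eq. (9),

$$\frac1R\le\exp\left(-\frac{e^{-2N}p\,T'}{CR\,T_8}\right).$$

This gives $mp\le R^C$ and proves Eq. (C3).

### 3. Summation over plateaus

Use the scales $T_6$ of the long plateaus as reference points. The first lies within $CN\ln R$ of $\Gamma_{\min}$ on the logarithmic scale. Between one reference point and the next, or the end of the range, all but a logarithmic length $CN\ln R$ belongs to a single long plateau.

Equations (C1) and (C2), together with monotonicity in $T$, therefore give both bounds of Eq. (12) from a reference point to any scale up to the next one. The error is at most $CN^2\ln R$. Summing over the plateaus gives a total error $CN^3\ln R=CN^5\le\eta$.
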